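\documentclass[10pt]{amsart}
\usepackage{amssymb}

\title[Mixed Tate Motives over PAC Fields]{The $K(\pi,1)$-Conjecture for Mixed Tate Motives
over Pseudo Algebraically Closed Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\N}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\bR}{\mathbf R}
\newcommand{\bT}{\mathbf T}
\newcommand{\bE}{\mathbf E}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fc}{\mathfrak c}
\newcommand{\To}{\longrightarrow}
\newcommand{\MT}{\mathrm{MT}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\DMT}{\mathrm{DMT}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\KGL}{\mathrm{KGL}}
\newcommand{\Li}{\mathrm{Li}}
\newcommand{\Log}{\mathrm{Log}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\BB}{\mathrm{Bar}}
\newcommand{\Th}{\mathrm{Th}}
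\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\begin{abstract}
We show that over a pseudo algebraically closed field of characteristic zero,
for instance a pseudo-finite field, the $K(\pi,1)$-conjecture of Bloch and
K\v r\'\i\v z follows from the Beilinson--Soul\'e vanishing conjecture. The
$\mathrm{Ext}$ groups of mixed Tate motives over such a field are then its
rational motivic cohomology groups, in all weights and degrees. We first treat the
algebraic closure, and then descend by lifting iterated integrals to families
whose singular points are all rational.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

Let $F$ be a field of characteristic zero. The vanishing conjecture of
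Beilinson and Soul\'e for $F$ says that
$$H^i(F,\Q(n))=0\qquad\text{for } i\le 0<n.$$
When it holds, the triangulated category $\DMT_F$ of Tate motives has a
$t$-structure \cite{L1}. Its heart $\MT_F$ is the category of finite
dimensional graded comodules over the Hopf algebra $\chi_F$ of \cite{BK}. The
{\it $K(\pi,1)$-conjecture} of \cite{BK} asks in addition that the maps
\begin{equation}\label{compare}
\mathrm{Ext}^i_{\MT_F}(\Q(0),\Q(n))\To H^i(F,\Q(n))=K_{2n-i}(F)^{(n)}_{\Q}
\end{equation}
be bijective. For formal reasons they are bijective for $i\le 1$ and injective
for $i=2$. For a number field the right side vanishes for $i\ge2$ by
\cite{Bor}, and the conjecture follows. For larger fields there is motivic
cohomology in higher degrees. Polylogarithmic descriptions of it are known in
degree $n-1$ by Bolbachan \cite{Bol}, and in weight three by Kupers, Rudenko and
Sierra \cite{KRS1}.

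We will deduce the $K(\pi,1)$-conjecture from the vanishing conjecture for the
following class of fields.

\begin{defn}
The field $F$ is pseudo algebraically closed (PAC for short) if every
geometrically irreducible variety over $F$ has a rational point.
\end{defn}

{\bf Remark.} Non-principal ultraproducts of distinct finite fields are PAC. If
$K$ is finitely generated over $\Q$, then for almost all
$(\sigma_1,\dots,\sigma_e)\in\mathrm{Gal}(\bar K/K)^e$ the common fixed field
of the $\sigma_i$ is PAC. Every field has a regular extension which is PAC, and
every projective profinite group is the absolute Galois group of a PAC field of
characteristic zero. See \cite{FJ} for these facts.

\medskip
Let $L_F$ be the Lie coalgebra of indecomposables of $\chi_F$, and let
$P_F\subset L_F$ be spanned by the motivic iterated integrals on the affine line
with arguments in $F$.

\begin{thm}\label{main}
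Let $F$ be a PAC field of characteristic zero, and assume the vanishing
conjecture for its algebraic closure. Then:
\begin{enumerate}
\item The maps \eqref{compare} are bijective for all $i$ and $n$, and
$D^b(\MT_F)\simeq\DMT_F$.
\item The Lie coalgebra $L_F/P_F$ is cofree, and so is $P_E/P_F$ for every
algebraic extension $E$ of $F$.
\end{enumerate}
\end{thm}

The proof is by descent from the algebraic closure. There we need a stronger
statement, which includes the universality and freeness conjectures of Goncharov
(\cite{G1}, \cite{G2}). Superscripts denote the weight.

\begin{thm}\label{closed}
Let $k$ be an algebraically closed field of characteristic zero which satisfies
the vanishing conjecture. Then $L_k=P_k$, the Lie coalgebra $L_k/L_k^1$ is
cofree, and the $K(\pi,1)$-conjecture holds for $k$.
\end{thm}

Both theorems assume the vanishing conjecture, about which we prove nothing. We
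also do not reach arbitrary fields.

The closest earlier work is \cite{KRS2}, where Kupers, Rudenko and Sierra prove
$L_F=P_F$ for number fields. From \cite{KRS1} and \cite{KRS2} we take the idea of
comparing polylogarithms with $K$-theory through the rank filtration and the
vanishing theorem of Galatius, Kupers and Randal-Williams \cite{GKR2}. The use of
distribution relations and a Vandermonde determinant to separate weights is due to
Charlton, Gangl, Radchenko and Rudenko \cite{CGRR}. The polylogarithms to which we
apply it are those of Rudenko \cite{Ru}. Lifting elements of $F(x)$ to polynomials
is the method of Bass and Tate \cite{BT}.

Here is the plan of the paper. Section 2 reviews mixed Tate motives and collects
three formal lemmas. In section 3 we show that iterated integrals over $k$ form a
cofree Lie coalgebra modulo weight one. Section 4 shows that the motives produced
by the Euler class are polylogarithmic. Section 5 recalls the rank filtration, and
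theorem \ref{closed} is proved in section 6. Section 7 contains the descent and the
proof of theorem \ref{main}. In section 8 we explain what remains to be done for
other fields.

\section{On Mixed Tate Motives and the $K(\pi,1)$-Property.}

All fields have characteristic zero. We regard the category $\DM_F$ of rational
motives as a stable symmetric monoidal $\infty$-category \cite{CD}, and
``commutative algebra'' means $E_\infty$-algebra. We write $M(X)$ for the
homological motive of $X$, $\Gamma(F,M)$ for $R\mathrm{Hom}(\Q,M)$, and $H^i(F,M)$
for its cohomology. Infinite sums and filtered colimits of Tate motives will be
allowed. Recall that $H^i(F,\Q(n))=0$ if $i>n$ or $n<0$.

If $E/F$ is algebraic, then $H^i(F,M)\to H^i(E,M)$ is injective by transfer. So
the vanishing conjecture for $\bar F$ implies it for all such $E$, and {\it we
assume it from now on}. The map $\chi_F\to\chi_E$ is injective on primitive
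elements, hence injective, and so is $L_F\to L_E$.

The following facts can be found in \cite{L1}, \cite{KM}, \cite{L2} and
\cite{EL}. Tate motives are the same as graded modules over the cycle algebra
$$\N_F=\bigoplus_{n\ge0}\Gamma(F,\Q(n)),$$
and $\chi_F=H^0\BB(\N_F)$, where $\BB(A)=\Q\otimes_A\Q$. The fiber functor
$\omega=\oplus\,\omega_n$ is $-\otimes_{\N_F}\Q$; here $\omega_n$ counts the
weight graded pieces $\Q(n)$. A Tate motive lies in the heart exactly when
$\omega$ sends it to degree zero. For $M$ in the heart, a vector in $\omega_0M$ and
a linear form on $\omega_nM$ give a {\it matrix coefficient} in $\chi_F^n$. The
regular comodule $\chi_F$ is an ind-motive with graded pieces
$\chi_F^m\otimes\Q(-m)$, and every graded Hopf subalgebra of $\chi_F$ is a
commutative algebra in $\DM_F$. The same formalism exists over the complement of
an arrangement of hyperplanes, or of torsion cosets in a torus.

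\begin{lem}\label{criterion}
Suppose that $\cA\subset\chi_F$ is a Hopf subalgebra with $H^i(F,\cA(n))=0$ for
all $i\ge2$ and all $n$. Then the $K(\pi,1)$-conjecture holds for $F$ and
$D^b(\MT_F)\simeq\DMT_F$.
\end{lem}
{\bf Proof.} By \cite[3.1.16]{BBD} and rigidity, it is enough to show that for
$M\in\MT_F$ and $i>0$ each class in $H^i(F,M)$ is killed by a monomorphism
$M\to M'$. For $i=1$ we take the extension defined by the class. For $i\ge 2$ we
use $M\subset M\otimes\cA$. The weight filtration of $M$ filters $M\otimes\cA$ by
twists of $\cA$, so $H^i(F,M\otimes\cA)=0$. The class therefore dies in a finite
dimensional subobject.\qed

\medskip
For a positively graded Lie coalgebra $\fc$ we write $H^i(\fc)^n$ for the
cohomology of the weight $n$ part of the standard complex $\wedge^\bullet\fc$. If
$\cA\subset\cB\subset\chi_F$ are Hopf subalgebras, let $\fc(\cB/\cA)$ be the
quotient of their Lie coalgebras of indecomposables.

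\begin{lem}\label{sequence}
Let $n>0$ and suppose that $\Gamma(F,\cB(j))=0$ for $0<j<n$. Put
$\fc=\fc(\cB/\cA)$. There is a long exact sequence
$$H^i(\fc)^n\To H^i(F,\cA(n))\To H^i(F,\cB(n))\To H^{i+1}(\fc)^n.$$
\end{lem}
{\bf Proof.} The map $\mathrm{Spec}\,\cB\to\mathrm{Spec}\,\cA$ is a torsor under
a pro-unipotent group with Lie coalgebra $\fc$. Its relative de Rham complex is a
resolution by ind-motives
$$0\To\cA\To\cB\To\cB\otimes\fc\To\cB\otimes\wedge^2\fc\To\cdots,$$
in which $(\wedge^i\fc)^m$ is a sum of copies of $\Q(-m)$. Twist by $n$ and apply
$\Gamma$. We have $\Gamma(F,\cB)=\Q$ and $\Gamma(F,\cB(j))=0$ for all other $j<n$.
So for $i\ge1$ the term $\cB\otimes\wedge^i\fc$ contributes exactly
$(\wedge^i\fc)^n$.\qed

\begin{lem}\label{SW}
A positively graded Lie coalgebra is cofree if and only if its cohomology
vanishes in degrees $\ge2$. A graded quotient of a cofree Lie coalgebra is cofree.
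\end{lem}
{\bf Proof.} This is the dual form of the Shirshov--Witt theorem. In the
generality we need, it is proved in \cite{LM}: a pro-unipotent group is free if and
only if it has cohomological dimension at most one, and closed subgroups of a free
one are free.\qed

\section{Iterated Integrals and Cofree Lie Coalgebras.}

For $a_0,\dots,a_{n+1}\in F$ we have the motivic iterated integral
$I(a_0;a_1,\dots,a_n;a_{n+1})\in\chi_F^n$, with the tangent vector
$\partial/\partial t$ at singular end points (\cite{G5}, \cite{DG}, \cite{L2}).
These elements generate a Hopf subalgebra $\cP_F$, whose Lie coalgebra is $P_F$.
From now on $I$ denotes the class in $P_F$. We use the following properties.
\begin{enumerate}
\item[(I1)] Shuffle products vanish. For a non-empty word $W$ we have
$I(a;W;c)=I(a;W;b)+I(b;W;c)$, and in particular $I(a;W;a)=0$. In weight $\ge2$,
$I$ is invariant under affine substitutions.
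\item[(I2)] The cobracket of $I(a_0;a_1,\dots,a_n;a_{n+1})$ is
$$\sum_{p<q}I(a_0;a_1,\dots,a_p,a_q,\dots,a_n;a_{n+1})\wedge
I(a_p;a_{p+1},\dots,a_{q-1};a_q),$$
where both factors are required to have positive weight.
\end{enumerate}

Consider words $w=y_{n_1,z_1}\cdots y_{n_d,z_d}$ with $n_i\ge1$ and
$z_i\in F^\times$, and put $|w|=\sum n_i$. They span a Hopf algebra under
deconcatenation and the quasi-shuffle product $*$, in which $y_{m,z}$ and
$y_{n,z'}$ contract to $y_{m+n,zz'}$. Its Lie coalgebra of indecomposables $Q_F$
is cofree \cite{Hof}. As in \cite{Ru}, for $j\ge0$ put
$$\Li_j(w)=(-1)^d\,I(0;0^j,1,0^{n_1-1},z_1,0^{n_2-1},\dots,
z_1\cdots z_{d-1},0^{n_d-1};z_1\cdots z_d).$$
It has weight $j+|w|$, and $\Li_0(w)$ is the usual multiple polylogarithm. For
$j\ge1$ we have:
\begin{enumerate}
\item[(I3)] $\Li_j(u*v)=0$ for non-empty words $u$ and $v$.
\item[(I4)] If $F$ is algebraically closed, then
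$\Li_j(w)=N^{j+|w|-d}\sum\Li_j(w')$. The sum is over the $N^d$ words $w'$
obtained by replacing each $z_i$ by an $N$-th root of it.
\end{enumerate}

For $j=0$ these are the regularized quasi-shuffle and distribution relations of
\cite{G3} and \cite{G4}. Modulo products, and in weight $\ge2$, they have no
correction terms except in (I3) when all letters equal $y_{1,1}$. To pass to
$j\ge1$, let $D$ be the derivation of the concatenation algebra with
$Dy_{n,z}=n\,y_{n+1,z}$. It is also a derivation of $*$. Shuffling with a single
$0$ gives $\Li_j(w)=\Li_0((-D)^jw)/j!$, and the exceptional case no longer occurs.

These identities are usually stated for the Hodge realization, which implies them
over our fields. Indeed, once the coincidences among the arguments are fixed, each
identity is pulled back from a stratum $X$ of an arrangement of hyperplanes or of
torsion cosets over a cyclotomic field. The Hodge realization, taken for all complex
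embeddings, is injective on $H^1(X,\Q(n))$ by \cite{Bor}. Hence it is injective on
$\chi_X$.

Finally we need the description of motives over a punctured line (\cite{EL},
\cite{L2}).
\begin{enumerate}
\item[(I5)] Let $S\subset F$ be finite, $U=\A^1_F-S$ with coordinate $t$, and
$b\in U(F)$. Then $L_U$ is spanned by $L_F$ and the elements
$I(b;s_1,\dots,s_m;t)$ with $s_i\in S$. Thus each $\xi\in L_U$ is the sum of its
value $\xi(b)$ and a combination of these elements.
\end{enumerate}

\begin{prop}\label{cofree}
If $k$ is algebraically closed, then $\fq=P_k/P_k^1$ is cofree.
\end{prop}

Let $\cF_m\subset\fq$ be spanned by the $\Li_j(w)$ with $j\ge1$ and
$1\le|w|\le m$, so that $\cF_0=0$. We need two lemmas on this filtration.

\begin{lem}\label{drop}
The weight $e$ part of $\fq$ is contained in $\cF_{e-1}$.
\end{lem}

\begin{lem}\label{deconcatenate}
Let $j\ge1$ and $|w|=m$. Modulo $\sum_{a+b<m}\cF_a\wedge\cF_b$ we have
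$$\delta\,\Li_j(w)\equiv\sum_{w=uv}\ \sum_{j'+j''=j}\Li_{j''}(v)\wedge\Li_{j'}(u),$$
where $u,v$ are non-empty and $j',j''\ge1$.
\end{lem}

{\bf Proof of proposition \ref{cofree}.} By the lemmas the filtration is finite
in each weight, and $\gr\,\fq$ is a bigraded Lie coalgebra. Its piece
$\gr_{m,j}$, of weight $m+j$, is spanned by the $\Li_j(w)$ with $|w|=m$. It is
enough to prove that $H^i(\gr\,\fq)^n=0$ for $i\ge2$ and each $n$.

Fix $n$. The sum of the $\gr_{m,j}$ with $j>nm$ is a coideal, because
$j'+j''>n(m'+m'')$ forces $j'>nm'$ or $j''>nm''$. Let $\fc$ be the quotient by this
coideal. It agrees with $\gr\,\fq$ in weights $\le n$. By (I3) and lemma
\ref{deconcatenate}, the formula
$$\rho(w)=\sum_{j=1}^{n|w|}\Li_j(w)$$
defines a morphism of Lie coalgebras $\rho:Q_k\to\fc$, up to the sign of the
cobracket. It respects the grading by $m$. By (I4), for each $N\ge 1$ its image
contains
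$$\sum_{w'}\rho(w')=N^{d-|w|}\sum_{j=1}^{n|w|}N^{-j}\,\Li_j(w).$$
The matrix $(N^{-j})$ with $1\le N,j\le n|w|$ is invertible. So the image contains
each $\Li_j(w)$, and $\rho$ is surjective. By lemma \ref{SW}, $\fc$ is cofree, and
its cohomology vanishes in degrees $\ge2$.\qed

\medskip
{\bf Proof of lemma \ref{drop}.} We may assume $e\ge2$. After a translation the
first letter of the iterated integral is $0$, and by (I1)
$$I(a_0;0,a_2,\dots,a_e;a_{e+1})=I(0;0,a_2,\dots,a_e;a_{e+1})
-I(0;0,a_2,\dots,a_e;a_0).$$
A term on the right vanishes if its end point is $0$ or if all its letters are
$0$. Otherwise, after a dilation, it equals $\pm\Li_j(w)$ with $j\ge1$ and
$|w|=e-j$.\qed

\medskip
{\bf Proof of lemma \ref{deconcatenate}.} Write
$\Li_j(w)=\pm I(0;0^j,b_1,\dots,b_m;c)$, where $b_1$ and $c$ are not zero, and apply
(I2).

Suppose that $a_p$ is one of the $b_r$, and that the second factor has weight
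$e$. Then the first factor lies in $\cF_{m-e}$, and the second lies in
$\cF_{e-1}$ by lemma \ref{drop}. Such terms can be discarded.

Suppose that $a_p$ is the starting point or one of the $j$ initial zeros. If
$a_q=0$ the second factor vanishes. If $a_q$ is the entry $b_1$ or the end point
$c$, one factor has only zero letters and vanishes in $\fq$. In the remaining
terms $a_q=b_r\ne0$ with $r>1$. They are the terms
$\Li_{j''}(v)\wedge\Li_{j'}(u)$ with $w=uv$ and $j'+j''=j$. Those with $j'=0$ or
$j''=0$ can be discarded, again by lemma \ref{drop}.\qed

\section{Simplices and the Euler Class.}

In this section and the next two, $k$ is algebraically closed. We use homological
degrees for the algebras below, and regard the weight $r$ part of $\N_k$ as
shifted by $2r$.

The Thom spaces of the tautological bundles on the $B\GL_r$ form a graded
commutative algebra in $\DM_k$. Passing to the lowest slice in each rank maps it
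to $\bE=\oplus_{r\ge 0}\Q(r)[2r]$. Composing with the zero section we get the Euler
class, a map of graded commutative algebras
\begin{equation}\label{euler}
\bigoplus_r M(B\GL_r)\To\bE.
\end{equation}
In rank $r$ it is the Chern class $c_r$.

For a vector space $V$ let $\Th(V)$ be the cone of $M(V-0)\to M(V)$. Restricting
to $k$-points gives maps of graded commutative algebras $\bR\to\bT\to\bE$, where
$$\bR_r=C_*(B\GL_r(k),\Q),\qquad\bT_r=\Th(k^r)_{h\GL_r(k)}.$$
By adjunction we get $e:\bR\to\N_k$, and therefore
$$e:H_{2n}(\BB(\bR)_n)\To\chi_k^n\To L_k^n.$$

\begin{prop}\label{eulerprop}
For $n\ge 1$ the image of this map is contained in $P_k^n$.
\end{prop}

We will cut the relevant motive into pieces of the kind studied in \cite{BGSV},
in the manner of the cellular complexes of Beilinson and Nori \cite{No}. Let
$V=k^n$ and let $L\subset V$ be a finite union of linear hyperplanes, possibly
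empty. A tuple $\tau=(v_0,\dots,v_d)$ in $V$ defines an affine map from the
algebraic simplex $\Delta^d$ to $V$. We write $\Delta^\tau-L$ for the preimage of
$V-L$.

\begin{defn}{\bf (General position).}
The tuple $\tau$ is general for $L$ if the following holds for every intersection
$Z$ of hyperplanes of $L$, of codimension $j\ge1$: any $j$ or fewer entries of
$\tau$ are linearly independent in $V/Z$, and any $j+1$ entries are affinely
independent in $V/Z$.
\end{defn}

For such $\tau$ let $M(\tau,L)$ be the motive of $\Delta^\tau-L$ relative to its
faces. It is the total cone of the cube formed by the $M(\Delta^\rho-L)$, where
$\rho$ runs over the faces of $\tau$.

\begin{lem}\label{simplex}
The motive $H(\tau,L)=M(\tau,L)[-d]$ lies in $\MT_k$. Its matrix coefficients
from $\omega_0$ to $\omega_n$ lie in $P_k^n$ modulo products.
\end{lem}
{\bf Proof.} The motive of an arrangement complement is mixed Tate, and $\omega_j$
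of it is its $j$-th homology, placed in degree $j$. This homology is determined by
the intersections of codimension $\le j$. Put $O_j=H_j(V-L)$. By general position,
$\omega_jM(\Delta^\rho-L)$ maps isomorphically to $O_j[j]$ if $\dim\rho\ge j$, and
is zero otherwise.

Hence $\omega_jM(\tau,L)=O_j[j]\otimes C$, where $C$ is the part in dimensions
$\ge j$ of the cochain complex of the $d$-simplex, with the $r$-cochains in degree
$d-r$. The only homology of $C$ is the space $Z^j$ of $j$-cocycles, in degree
$d-j$. So $H(\tau,L)$ is in the heart, and $\omega_jH(\tau,L)=O_j\otimes Z^j$.

If $d<n$ then $\omega_n=0$ and there is nothing more to prove. If $d\ge n$, the
projections of the cube give morphisms $H(\tau,L)\to H(\rho,L)$ for the
$n$-dimensional faces $\rho$, which are jointly injective on $\omega_n$. So we may
assume $d=n$. Now $\omega_n=O_n$, and $\omega_0$ is spanned by the oriented
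simplex. Fix a linear form on $O_n$ and let $\varphi(\tau)\in L_k^n$ be the
resulting matrix coefficient. Exchanging two vertices reverses the orientation, so
it changes the sign of $\varphi$.

Join two general tuples by a line $\tau(t)$ in $V^{n+1}$. The tuple $\tau(t)$ is
general on an open set $U=\A^1-S$ containing $0$ and $1$. Over $U$ all the
intersections of hyperplanes and faces are empty or are bundles of affine spaces.
The computation above therefore gives an object of $\MT_U$, and an element of
$L_U^n$ with values $\varphi(\tau(t))$. By (I5) the class of $\varphi(\tau)$ in
$L_k^n/P_k^n$ does not depend on $\tau$. It is also alternating, so it is
zero.\qed

\medskip
{\bf Proof of proposition \ref{eulerprop}.} Put $K=(\bT\otimes_{\bR}\Q)_n$ and
$M=H_{2n}(K)$. Then $\omega_0M=H_{2n}(\BB(\bR)_n)$. The motive $M$ maps to
$H_{2n}((\bE\otimes_{\N_k}\Q)_n)$, which is the part of weight $\le n$ of the
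regular comodule, twisted by $n$. On $\omega_0$ this map is $e$. So the image of
$e$ consists of matrix coefficients of $M$ from $\omega_0$ to $\omega_n$.

Let $G=\GL(V)$, viewed as a discrete group. By the bar resolution, $K$ is the
homotopy quotient by $G$ of a complex whose $p$-th term is
$$\bigoplus_{V=V_0\oplus\dots\oplus V_p}\Th(V_0),\qquad V_1,\dots,V_p\ne0.$$
The differential merges two neighbouring summands. Put
$W=V_1\oplus\dots\oplus V_p$. The inclusion of $V_0$ in $V$ identifies $\Th(V_0)$
with the cone of $M(V-W)\to M(V)$, and the maps in the complex then become open
inclusions. Next replace each $M(V-W)$ by the ordered \v Cech complex of its
covering by the complements of all the hyperplanes containing $W$.

We obtain a $G$-equivariant complex in degrees $\ge0$ whose terms are sums of
motives $M(V-L_\beta)$. Here $\beta$ runs over a graded $G$-set, each $L_\beta$ is
a finite union of hyperplanes, and the differential is a signed sum of open
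inclusions.

Let $E_\beta$ be the semi-simplicial set of all tuples in $G\times V$ whose image
in $V$ is general for $L_\beta$. It is acyclic, since a finite subcomplex can be
coned off with a general vertex. It grows when $L_\beta$ shrinks, and $G$ acts
freely on $G\times V$. Thus we have a morphism
$$K'=\mathrm{Tot}\Bigl(\bigoplus_\beta\operatorname*{hocolim}_{\tau\in E_\beta}
M(\Delta^\tau-L_\beta)\Bigr)_{hG}\To
\mathrm{Tot}\Bigl(\bigoplus_\beta\operatorname*{hocolim}_{\tau\in E_\beta}
M(V-L_\beta)\Bigr)_{hG}=K.$$
It is an isomorphism on $\omega_0$, since $\omega_0$ of each of these varieties is
$\Q$. So the coefficients in question are also coefficients of $H_{2n}(K')$.

Filter $K'$ by $\deg\beta+\dim\tau$. The $m$-th graded piece is a sum of objects
$H(\tau,L_\beta)[m]$, one for each orbit of pairs $(\beta,\tau)$. By the first part
of lemma \ref{simplex}, $H_{2n}(K')$ is then a subquotient of a sum of motives
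$H(\tau,L_\beta)$. The second part of the lemma completes the proof.\qed

\section{Review of the Rank Filtration.}

Let $X=\coprod_{r\ge0}X_r$ be a graded $E_\infty$-monoid with $X_0$ a point. Denote
by $K(X)$ the rationalization of its group completion. It has a natural exhaustive
filtration $F_rK(X)$, the rank filtration of Rognes \cite{Ro}. The quotient
$\gr_rK(X)$ is the rank $r$ part of the derived indecomposables of the commutative
algebra $C_*(X,\Q)$; see \cite{GKR1} and \cite{KRS1}.

For $X=\coprod B\GL_r(k)$ this algebra is $\bR$, and $K(X)$ is the rational
$K$-theory spectrum $K_k$ of $k$. We need the following theorem, which holds for
every infinite field.

\begin{thm}\label{GKRW}
(\cite{GKR2}) For $r\ge2$ and $d\le2r-2$ we have $\pi_d\,\gr_rK_k=0$.
\end{thm}

The Chern character is an equivalence of commutative algebras
$\KGL_\Q\simeq\oplus_{j\in\mathbb Z}\Q(j)[2j]$; see \cite[\S14.2]{CD}. For a
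commutative algebra $\cA$ in $\DM_k$ we put
$$K_k(\cA)=\Gamma(k,\KGL_\Q\otimes\cA)=\bigoplus_j\Gamma(k,\cA(j))[2j].$$
Let $\Log\subset\cP_k$ be the Hopf subalgebra generated by
$\chi_k^1=k^\times\otimes\Q$. As one sees on weight graded pieces, it is the
commutative algebra obtained by killing the tautological map
$\chi_k^1\otimes\Q(-1)[-1]\to\Q$. The algebra $\Lambda=C_*(Bk^\times,\Q)$ is free
on $\chi_k^1$ in degree one, and it acts on $K_k$ by tensoring with lines. Hence
$$K_k(\Log)\simeq K_k\otimes_\Lambda\Q=(K_k)_{hBk^\times}.$$
Tensoring with a line preserves the rank, so $K_k(\Log)$ inherits the rank
filtration. Homotopy orbits under a connected group preserve both the connectivity
and the lowest homotopy group. Theorem \ref{GKRW} therefore gives:

\begin{cor}\label{rank}
Let $n\ge2$ and $d\le2n-1$. The map $\pi_dF_nK_k(\Log)\to\pi_dK_k(\Log)$ is
surjective. The group $\pi_d\,\gr_nK_k(\Log)$ is zero for $d\le2n-2$, and equals
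$\pi_{2n-1}\gr_nK_k$ for $d=2n-1$.
\end{cor}

\section{Proof of Theorem \ref{closed}.}

Write $\cP=\cP_k$ and $B(j)=\Gamma(k,\cP(j))$. Then $B=\oplus_{j\ge0}B(j)$ is a
graded commutative algebra under $\N_k$. For $j>0$ the cohomology of $B(j)$ lies in
degrees $1,\dots,j$. We have $B(1)=0$ because $\cP$ contains $\chi_k^1$. We have
$H^2B(2)=0$ because $K_2(k)$ is generated by symbols. In particular
\begin{equation}\label{pitwo}
\pi_2K_k(\cP)=\bigoplus_jH^{2j-2}B(j)=0.
\end{equation}

We will show that $B(n)=0$ for all $n>0$. So let $n\ge2$ and {\it assume that
$B(j)=0$ for $0<j<n$}. The next lemma says that, with coefficients in $\cP$,
bundles of rank less than $n$ then carry no characteristic classes.

\begin{lem}\label{points}
There is a graded $E_\infty$-semiring $X=\coprod X_r$ under $\coprod B\GL_r(k)$
with the following properties.
\begin{enumerate}
\item $X_r$ is contractible for $r<n$, and $c_n$ gives an equivalence
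$X_n\simeq\Omega^\infty B(n)[2n]$.
\item The ring map $K_k\to K_k(\cP)$ factors through $K(X)$.
\item The algebra map $\bR\xrightarrow{e}\N_k\to B$ factors through $C_*(X,\Q)$,
by a map which is $c_r$ in rank $r$.
\end{enumerate}
\end{lem}
{\bf Proof.} Let $Y$ be a presheaf of spaces on smooth $k$-schemes. The diagonal
makes $M(Y)\otimes\cP$ a cocommutative coalgebra in $\cP$-modules. Let $Y(\cP)$ be
the space of coalgebra maps $\cP\to M(Y)\otimes\cP$. The functor $Y\mapsto Y(\cP)$
preserves finite products, because the product of cocommutative coalgebras is
their tensor product. There is a natural map $Y(k)\to Y(\cP)$. We set
$X_r=B\GL_r(\cP)$, with the operations induced by $\oplus$ and $\otimes$.

For $E\in\DM_k$ the counit $M(\Omega^\infty E)\to E$ gives a map
$$(\Omega^\infty E)(\cP)\To\Omega^\infty\Gamma(k,E\otimes\cP).$$
This is a lax monoidal transformation between functors of $E$ which preserve
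finite products. So it respects both the additive and the multiplicative
$E_\infty$-structures \cite{GGN}. Applying it to the map of semirings
$\coprod B\GL_r\to\Omega^\infty\KGL_\Q$ gives (2). Applying it to \eqref{euler}
gives (3).

The module $M(B\GL_r)\otimes\cP$ is a sum of objects $\cP(j)[2j]$ with $j\ge0$ and
finite multiplicities. A compact motive has no maps to $\cP(j)[2j]$ once $|j|$ is
large. So such sums, and the corresponding sums with $j\le0$, are also products.
On these modules duality is therefore an anti-equivalence compatible with tensor
products. The dual of $M(B\GL_r)\otimes\cP$ is the free commutative $\cP$-algebra
on the Chern classes $c_1,\dots,c_r$. It follows that
$$X_r\simeq\prod_{j=1}^r\Omega^\infty B(j)[2j],$$
which gives (1).\qed

\medskip
Apply lemma \ref{sequence} to $\Log\subset\cP$. Here $\fc=\fq$, which is cofree by
proposition \ref{cofree}. So
\begin{equation}\label{onto}
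H^i(k,\Log(n))\To H^iB(n)
\end{equation}
is surjective for $i\ge1$. We will show that it is zero for $1\le i\le n$. Put
$d=2n-i$, so that $2\le d\le2n-1$. The map \eqref{onto} is a direct summand of
$\pi_dK_k(\Log)\to\pi_dK_k(\cP)$.

The group $Bk^\times$ acts on $X$ through the contractible space $X_1$. By lemma
\ref{points}(2) we get maps of $K_k$-algebras
$$K_k(\Log)=K_k\otimes_\Lambda\Q\xrightarrow{\ \alpha\ }K(X)\To K_k(\cP),$$
and $\alpha$ respects the rank filtrations. The composite is the map induced by
$\Log\subset\cP$. Indeed, two $K_k$-algebra maps from $K_k\otimes_\Lambda\Q$ to
$K_k(\cP)$ differ by an element of $\mathrm{Hom}(\chi_k^1,\pi_2K_k(\cP))$, and this
group is zero by \eqref{pitwo}.

In ranks less than $n$, the algebra $C_*(X,\Q)$ agrees with a polynomial algebra
on one generator of rank one. Hence $F_{n-1}K(X)=\Q$, and $\gr_nK(X)$ is the
reduced chain complex of $X_n$. In particular $\pi_dF_nK(X)$ injects into
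$\pi_d\,\gr_nK(X)$. By corollary \ref{rank}, the map \eqref{onto} is therefore zero
as soon as
\begin{equation}\label{graded}
\pi_d\,\gr_nK_k(\Log)\To\pi_d\,\gr_nK(X)
\end{equation}
is zero.

For $i\ge2$ the source of \eqref{graded} vanishes by corollary \ref{rank}. So
$H^iB(n)=0$ for $i\ge2$.

Now let $i=1$. By what we have just proved, $X_n$ is an Eilenberg--MacLane space
in degree $2n-1$, and $c_n$ identifies $\pi_{2n-1}\gr_nK(X)$ with $H^1B(n)$. The
derived indecomposables of $B$ in weight $n$ are $B(n)$ itself. By lemma
\ref{points}(3), the map \eqref{graded} is then the one induced on derived
indecomposables by $\bR\to\N_k\to B$, namely
$$\pi_{2n-1}\gr_nK_k\To L_k^n\To H^1B(n).$$
For an augmented commutative algebra over $\Q$, the bar construction is the
symmetric algebra on the shifted derived indecomposables, and so surjects onto them
in homology. Hence the first arrow lands in $P_k^n$ by proposition
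\ref{eulerprop}. The second arrow kills $P_k^n$. Indeed
$\Q\otimes_{\N_k}B=\omega(\cP)$ is the algebra $\cP$, and the composite
$$\Q\otimes_{\N_k}B\To\Q\otimes_{\N_k}\Q\To\Q\otimes_B\Q$$
factors through $\Q\otimes_BB=\Q$. Thus \eqref{graded} is zero, and $H^1B(n)=0$.

By induction $B(n)=0$ for all $n>0$. If $\chi_k/\cP$ were not zero, it would contain
some $\Q(-n)$ with $n>0$. Since $H^0(k,\chi_k(n))=0$, this would give a non-zero
class in $H^1B(n)$. So $\cP=\chi_k$ and $L_k=P_k$. The other two assertions follow
from proposition \ref{cofree} and lemma \ref{criterion}.\qed

\section{Split Lifts and Proof of Theorem \ref{main}.}

Now $F$ is a PAC field and $k=\bar F$. Let $E=F(x)$ be a finite extension.

\begin{defn}{\bf (Split lift).}
A split lift of a set of distinct elements $a_0,\dots,a_r\in E$ is a set of
polynomials $f_0,\dots,f_r\in F[t]$ with $f_i(x)=a_i$, such that every difference
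$f_i-f_j$ with $i\ne j$ has all its roots in $F$.
\end{defn}

\begin{prop}\label{split}
Every finite subset of $E$ has a split lift.
\end{prop}
{\bf Proof.} Let $\pi$ be the minimal polynomial of $x$, of degree $d$, and let
$\bar a_i$ be the polynomial of degree less than $d$ which represents $a_i$. We look
for a lift of the form
$$f_i=\bar a_i+\pi g_i,\qquad\deg g_i\le3.$$
The tuples $(g_0,\dots,g_r)$ form an affine space over $F$. Let $T$ be the open
subset on which each $f_i-f_j$ has degree $D=d+3$ and simple roots. Let $Y\to T$ be
the covering which parametrizes an ordering of the roots of each difference. It is
a torsor under $\Sigma=\prod_{i<j}S_D$, and a rational point of $Y$ gives a split
lift. Since $F$ is PAC, it is enough to show that $T$ is non-empty and that the
geometric monodromy group is all of $\Sigma$. We work over $k$.

First consider a single difference $h=c+\pi g$, where $c=\bar a_i-\bar a_j$ and $g$
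runs over the space $\A^4$ of polynomials of degree $\le3$. Since $a_i\ne a_j$, the
polynomial $c$ is prime to $\pi$, so no root of $h$ is a root of $\pi$. Away from the
roots of $\pi$, requiring $h$ to vanish on a divisor of degree $m\le4$ imposes $m$
independent affine conditions on $g$.

It follows that the $h$ with a multiple root are parametrized by an irreducible
variety of dimension $3$. Those with a triple root, those with two double roots,
and those with a multiple root and $\deg g\le2$ form sets of dimension at most $2$.
So the general $h$ has $D$ simple roots, and $T$ is non-empty. Moreover there is a
divisor $Z\subset\A^4$ whose general point has degree $D$ and exactly one multiple
root, a double one. The monodromy around $Z$ is a transposition.

The variety of triples $(g,s,s')$, where $s\ne s'$ are roots of $h$, is a bundle of
affine planes over an open subset of $\A^2$. It is irreducible, so the monodromy is
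doubly transitive. A doubly transitive group containing a transposition is $S_D$.

Now let $\{i,j\}\ne\{i',j'\}$. The linear map $(g_i-g_j,\,g_{i'}-g_{j'})$ to
$\A^4\times\A^4$ is surjective. So at a general point of the divisor
$g_i-g_j\in Z$, all the other differences have $D$ simple roots. The monodromy group
therefore contains an element which is a transposition in the factor $\{i,j\}$ and is
trivial in the other factors. Since the group surjects onto the factor $\{i,j\}$,
the conjugates of this element generate that factor. Hence the group is
$\Sigma$.\qed

\begin{cor}\label{relative}
For every algebraic extension $E$ of $F$, the Lie coalgebra $P_E/P_F$ is cofree.
\end{cor}
{\bf Proof.} Cohomology commutes with filtered unions, so by lemma \ref{SW} we may
assume that $E=F(x)$ with $x\notin F$. For a word $W=s_1\cdots s_m$ with letters in
$F$, let $\lambda(W)$ be the class of $I(0;W;x)$ in $P_E/P_F$. By (I1), $\lambda$
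kills shuffle products, and $I(b;W;x)$ has class $\lambda(W)$ for every $b\in F$. In
formula (I2) for $I(0;W;x)$, the second factor lies in $P_F$ unless $a_q=x$.
Therefore
$$\delta\lambda(s_1\cdots s_m)=\sum_{p=1}^{m-1}\lambda(s_1\cdots s_p)\wedge
\lambda(s_{p+1}\cdots s_m).$$
So $\lambda$ is a morphism to $P_E/P_F$ from the cofree Lie coalgebra on the set $F$.
By lemma \ref{SW} it is enough to show that it is surjective.

Let $a_0,\dots,a_{n+1}\in E$. Choose a split lift of the set of their values, and let
$f_i$ be the lift of $a_i$. Let $S\subset F$ be the set of roots of the non-zero
differences $f_i-f_j$. On $U=\A^1_F-S$ each difference is zero or invertible, so we
have an element
$$\xi=I(f_0;f_1,\dots,f_n;f_{n+1})\in L_U.$$
Choose $b\in U(F)$. By (I5) we can write $\xi=\xi(b)+\sum_Wc_W\,I(b;W;t)$, where the
$W$ are words in $S$ and $c_W\in\Q$. The term $\xi(b)$ is an iterated integral with
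arguments $f_i(b)\in F$, so it lies in $P_F$. Evaluating at $x\in U(E)$ we find that
$I(a_0;a_1,\dots,a_n;a_{n+1})$ has class $\sum c_W\lambda(W)$.\qed

\medskip
{\bf Proof of theorem \ref{main}.} In section 6 we saw that $\chi_k=\cP_k$ and that
$\Gamma(k,\chi_k(j))=0$ for $j>0$. Lemma \ref{sequence}, applied over $k$ to
$\cP_F\subset\chi_k$, gives
\begin{equation}\label{descent}
H^i(k,\cP_F(n))\cong H^i(P_k/P_F)^n\qquad\text{for } n>0.
\end{equation}
By corollary \ref{relative} this vanishes for $i\ge2$. The group $H^i(F,\cP_F(n))$
injects into it, so
$$H^i(F,\cP_F(n))=0\qquad\text{for }i\ge2.$$
For $n\le0$ the same vanishing is clear. Now lemma \ref{criterion} gives (1).

By (1), and because the regular comodule is injective, we have
$\Gamma(F,\chi_F(j))=0$ for $j>0$. Lemma \ref{sequence}, applied over $F$ to
$\cP_F\subset\chi_F$, gives $H^i(L_F/P_F)^n\cong H^i(F,\cP_F(n))=0$ for $i\ge2$. So
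$L_F/P_F$ is cofree. Together with corollary \ref{relative} this proves (2).\qed

\section{Miscellaneous Remarks.}

\begin{eg}
Let $F=\prod_p\mathbb F_p/\mathcal U$, where $\mathcal U$ is a non-principal
ultrafilter on the primes. This field is PAC, and its algebraic closure is isomorphic
to $\mathbb C$. So the vanishing conjecture for $\mathbb C$ implies the
$K(\pi,1)$-conjecture for $F$. Here $H^n(F,\Q(n))\ne0$ for every $n\ge0$, since $F$
has infinite transcendence degree. The category $\MT_F$ then has infinite
cohomological dimension, unlike that of a number field.
\end{eg}

\begin{rem}
For a PAC field we have shown that $L_F/P_F$ is cofree. Goncharov's universality
conjecture says that it is zero. We have proved this only when $F$ is algebraically
closed.
\end{rem}

\begin{rem}
The PAC hypothesis was used only to find a point on the variety $Y$ of proposition
\ref{split}. In particular \eqref{descent} holds for every $F$ whose algebraic closure
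satisfies the vanishing conjecture. Taking Galois invariants gives
$$H^i(F,\cP_F(n))\cong\bigl(H^i(P_{\bar F}/P_F)^n\bigr)^{\mathrm{Gal}(\bar F/F)}.$$
If these invariants vanish for $i\ge2$, then $F$ satisfies the
$K(\pi,1)$-conjecture. They vanish for $i=1$ and all $n$ if and only if $L_F=P_F$. We
do not know either statement for $\mathbb C(x,y)$ or for $\Q_p$.
\end{rem}

\end{document}
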